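# The classification of $n$-dependent fields of positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hempel proved that infinite $n$-dependent fields are Artin–Schreier closed. We strengthen this to a complete classification. An infinite field of characteristic $p$ is $n$-dependent if and only if it has no separable extension of degree divisible by $p$ and carries a henselian valuation with separably closed residue field. This proves, in positive characteristic, Shelah's conjecture on NIP fields and the Chernikov–Hempel conjecture that $n$-dependent fields are NIP. In characteristic $0$ we prove both conjectures, and the henselianity conjecture, for bounded fields.

## 1. Introduction

A theory is *$n$-dependent* if no formula $\varphi(\bar x;\bar y_1,\dots,\bar y_n)$ shatters products $Y_1\times\dots\times Y_n$ of arbitrarily large finite sets. For $n=1$ this is NIP. There are three main conjectures about such fields.

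* **Shelah's conjecture.** An infinite NIP field is separably closed, is real closed, or has a nontrivial henselian valuation.
* **The henselianity conjecture.** Every NIP valued field is henselian.
* **The Chernikov–Hempel conjecture** [CH]. Every $n$-dependent pure field is NIP.

### Previous results

Hempel [He], extending Kaplan–Scanlon–Wagner [KSW], proved that infinite $n$-dependent fields are Artin–Schreier closed. Chernikov and Hempel [CH] proved that $n$-dependent valued fields of positive characteristic are henselian; the NIP case is due to Johnson. Anscombe–Jahnke [AJ] and Boissonneau [Bo] analysed NIP and $n$-dependent henselian fields in terms of their residue fields. None of these results produces a valuation.

Johnson [Jo2] proved Shelah's conjecture for fields of finite dp-rank. Recently Conant, Freitag, Terry and Ye [CFTY] proved that infinite *stable* fields of positive characteristic are separably closed.

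### New results

**Theorem A.** *For an infinite field $K$ of characteristic $p>0$, the following are equivalent.*

1. *$K$ is $n$-dependent for some $n$.*
2. *$K$ is NIP.*
3. *$K$ has no finite separable extension of degree divisible by $p$, and $K$ has a possibly trivial henselian valuation with separably closed residue field.*

*If these hold, the absolute Galois group of $K$ is abelian, and $K$ is separably closed or has a nontrivial henselian valuation definable in the language of rings.*

In characteristic $0$ we need a finiteness condition:

**(F)** $L^\times/L^{\times\ell}$ is finite for every finite extension $L/K$ and every prime $\ell$.

It holds if $K$ is *bounded*, that is, has finitely many extensions of each degree.

**Theorem B.** *Let $K$ be a field of characteristic $0$ satisfying* (F).

1. *If a valued field $(K,v)$ is $n$-dependent, then $v$ is henselian.*
2. *If $K$ is $n$-dependent, then $K$ is NIP. Moreover, it is algebraically closed, is real closed, or has a nontrivial henselian valuation definable in the language of rings.*

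**Corollary C.** *Let $K$ be an infinite $n$-dependent field.*

1. *If $K$ has positive characteristic and does not have the strict order property, it is separably closed.*
2. *If $K$ is superrosy, it is algebraically closed or real closed. If $K$ is supersimple, it is algebraically closed.*

To my knowledge, Theorems A and B are new already for $n=1$. Corollary C(1) contains the theorem of [CFTY]. For $n=1$, the superrosy statement is a conjecture of Ealy, Krupiński and Pillay ([EKP], [Kr, Conjecture 2]). We do not settle the conjectures in characteristic $0$ without (F).

### Method

Colour $K^\times$ by its $\ell$-th power classes. The colouring has a Ramsey property. This is clear if there are finitely many colours. In characteristic $p$ we deduce it by adapting the Frobenius argument of [CFTY].

The main new step, in §3, extracts an absolute value on a finitely generated field from this Ramsey property. It uses a construction of Lorenzen [Lo] and a theorem of Strassen [St]. In §4 we iterate it to show that the colouring is either continuous for finitely many absolute values or violates $n$-dependence. In §5 we pass to arbitrary fields.

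In §6 we reduce to one valuation by comparing roots of unity at two valuations, an idea related to arguments in [Jo1] and [HHJ]. The general plan of obtaining valuations from multiplicative subgroups goes back to Koenigsmann, and was pursued for NIP fields in [DHK].

## 2. Conventions and quoted results

"Definable" allows parameters. "Finitely generated" for fields means over the prime field. We write $[m]=\{0,\dots,m-1\}$, and $\zeta_\ell$ for a primitive $\ell$-th root of unity. Standard valuation theory is in [EP]. A nontrivial valuation on a finitely generated field has finite rank, and so has a coarsening given by a nontrivial absolute value.

**Fact 2.1** [He]. *An infinite $n$-dependent field $K$ of characteristic $p$ has no finite separable extension of degree divisible by $p$, and contains $\overline{\mathbb F}_p$.*

The first statement is [He, Corollary 6.4]. It implies that $K\cap\overline{\mathbb F}_p$ is infinite, hence PAC. This subfield is then algebraically closed by [He, Theorem 7.3].

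**Fact 2.2** [CH]. *An $n$-dependent valued field of positive characteristic is henselian.*

A valuation is *$\ell$-henselian* if it extends uniquely to the maximal Galois pro-$\ell$ extension. Compositions of $\ell$-henselian valuations are $\ell$-henselian. Let $v_K$ and $v_K^\ell$ be the canonical henselian and $\ell$-henselian valuations of $K$.

**Fact 2.3** ([EP, §4.4], [JK]).

1. *If $Kv_K$ is not separably closed, every henselian valuation on $K$ is a coarsening of $v_K$.*
2. *If $Kv_K^\ell$ has a cyclic extension of degree $\ell$, then $v_K^\ell$ is the finest $\ell$-henselian valuation on $K$.*
3. *If $K$ has a cyclic extension of degree $\ell$ and a nontrivial $\ell$-henselian valuation, then $v_K^\ell$ is nontrivial.*
4. *If $\ell\ne\operatorname{char}K$ and $\zeta_\ell,\sqrt{-1}\in K$, then $v_K^\ell$ is definable in the language of rings.*

**Fact 2.4** ([AJ, Theorem 5.1], combined with [Bo, Theorem 1.2] for part 2).

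1. *A henselian, separably defectless valued field of characteristic $p$, with $p$-divisible value group and algebraically closed residue field, is NIP.*
2. *If the pure field $K$ is $n$-dependent and has a henselian valuation with NIP residue field, then $K$ is NIP.*

**Fact 2.5** (Density Hales–Jewett theorem [FK]). *Let $V$ be finite and $\delta>0$. For large $N$, every subset of $V^N$ of density at least $\delta$ contains a combinatorial line.*

**Fact 2.6.** *Fix $n,m$ and $\delta>0$. For large $s$, every family of at least $2^{\delta s^n}$ subsets of $[s]^n$ shatters a product of $n$ sets of size $m$.*

Indeed, by the Sauer–Shelah lemma the family shatters a set whose density is bounded below in terms of $\delta$. That set contains such a product by Erdős's theorem [Er].

**Fact 2.7** (Strassen [St]; see [Zu, Chapter 2]). *Let $S\supseteq\mathbb N$ be a commutative semiring with a preorder compatible with addition and multiplication. Suppose that the preorder induces the usual order on $\mathbb N$, and that for all $a$ and all $b\neq0$ there is $r\in\mathbb N$ with $a\le rb$. Then there is a monotone unital semiring homomorphism $S\to\mathbb R_{\ge0}$.*

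## 3. Absolute values from affine-invariant partitions

In this section $F$ is an infinite finitely generated field. Let $\Omega$ be a set of equivalence relations on $F$ that is closed in $2^{F\times F}$ and invariant under pullback by the maps $z\mapsto a+\lambda z$ with $\lambda\neq0$. Assume:

**(R)** Every finite subset of $F$ lies in one class of some $E\in\Omega$ that has at least two classes.

**Proposition 3.1.** *There are a nontrivial absolute value on $F$ and $E\in\Omega$ such that $\{z:|z|<1\}$ lies in an $E$-class not containing $1$.*

*Proof.* For nonempty $X\subseteq F$, let $\operatorname{cl}X$ be the intersection of all classes of members of $\Omega$ that contain $X$. This is a closure operator, and it commutes with invertible affine maps. By compactness of $\Omega$, $\operatorname{cl}X$ is the union of the closures of the finite nonempty subsets of $X$. By (R), $\operatorname{cl}X\ne F$ when $X$ is finite. Moreover,
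$$\operatorname{cl}X+\operatorname{cl}Y\subseteq\operatorname{cl}(X+Y),\qquad \operatorname{cl}X\cdot\operatorname{cl}Y\subseteq\operatorname{cl}(X\cdot Y).\tag{1}$$
To see the first inclusion, note that $\operatorname{cl}X+y\subseteq\operatorname{cl}(X+Y)$ for $y\in Y$. So for $x\in\operatorname{cl}X$ we have $x+\operatorname{cl}Y=\operatorname{cl}(x+Y)\subseteq\operatorname{cl}(X+Y)$. The second is proved in the same way. In particular, closures of additive subgroups are subgroups, and closures of subrings are subrings.

It suffices to find a nontrivial absolute value such that
$$1\notin\operatorname{cl}W\quad\text{for every finite }W\text{ with }0<\max_{w\in W}|w|<1.\tag{2}$$
Let $\mathcal M$ be the monoid of nonzero finitely generated additive subgroups of $F$, where $IJ$ is the subgroup generated by the products. Write $\langle W\rangle$ for the additive subgroup generated by $W$.

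**Case 1: $\operatorname{cl}I\ne F$ for all $I\in\mathcal M$.** Following Lorenzen, put
$$I\preceq J\iff IV\subseteq\operatorname{cl}(JV)\text{ for some }V\in\mathcal M.$$
By (1), a witness $V$ can be replaced by $VV'$ for any $V'\in\mathcal M$. It follows that $\preceq$ is a preorder, that $IL\preceq JL$ if and only if $I\preceq J$, and that $I+J$ is a least upper bound of $I$ and $J$. After identifying equivalent elements, $\mathcal M$ therefore embeds in its ordered group of fractions. This group is lattice-ordered, with $I/L\vee J/L=(I+J)/L$.

We claim that $\langle c\rangle\not\preceq\langle1\rangle$ for some $c\in F^\times$. Otherwise each $c\in F^\times$ has a $V_c\in\mathcal M$ with $cV_c\subseteq\operatorname{cl}V_c$, and hence $c\operatorname{cl}V_c\subseteq\operatorname{cl}V_c$. Let $c_1,\dots,c_k$ be nonzero generators of the field $F$. Let $R$ be the ring they generate, and put $V=V_{c_1}\cdots V_{c_k}$. Then $\operatorname{cl}V$ is an $R$-module. For $0\neq a\in V$ we obtain
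$$a\operatorname{cl}R=\operatorname{cl}(aR)\subseteq\operatorname{cl}V\neq F.$$
Thus $\operatorname{cl}R$ is a proper subring with fraction field $F$. It lies in a proper valuation ring, and hence in the closed unit ball of a nontrivial absolute value. Choose $c$ outside that ball. After rescaling $V_c$ we may assume $V_c\subseteq R$. Then $c^jV_c\subseteq\operatorname{cl}R$ for all $j\geq 0$, which is impossible. This proves the claim.

Every lattice-ordered abelian group is a subdirect product of totally ordered groups. So there is a join-preserving homomorphism $\phi$ into a totally ordered group with $\phi\langle c\rangle>1$ for some $c$. Let $W\not\subseteq\{0\}$ be finite and let $0\ne a\in\operatorname{cl}\langle W\rangle$. Then $\langle a\rangle\preceq\langle W\rangle$, so
$$\phi\langle a\rangle\le\max_{0\neq w\in W}\phi\langle w\rangle .$$
In particular, $a\mapsto\phi\langle a\rangle$ is a nontrivial valuation, written multiplicatively. Its rank one coarsening satisfies the same inequality, and hence (2).

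**Case 2: $\operatorname{cl}I=F$ for some $I=\langle g_1,\dots,g_k\rangle$, with all $g_i\neq 0$.** Then $I$ is infinite, so $\operatorname{char}F=0$. Let $S=\mathbb N[F^\times]$ be the semiring of formal sums $\sum_i[a_i]$, and put
$$Z\Big(\sum_i[a_i]\Big)=\sum_i\{-a_i,0,a_i\}\subseteq F,\qquad Z(0)=\{0\}.$$
Thus $Z(s+s')=Z(s)+Z(s')$ and $Z([a]s)=aZ(s)$. With $g=\sum_i[g_i]$, define
$$s\le s'\iff Z(sg)\subseteq\operatorname{cl}Z(s'g).$$
By (1), this preorder is compatible with addition and multiplication, and
$$Z(s)\subseteq\operatorname{cl}Z(s')\ \Longrightarrow\ s\le s'.\tag{3}$$
In particular $0\le s$ for all $s$. The finite sets $Z(rg)$, $r\in\mathbb N$, increase to $I$.

If $r+1\le r$ in $S$, then $r'\le r$ for all $r'\in\mathbb N$. This gives $\operatorname{cl}Z(rg)=F$, contrary to (R). So the order on $\mathbb N$ is the usual one. Since $F=\bigcup_r\operatorname{cl}Z(rg)$, each element of $S$ lies below an integer. Finally, if $s'\neq0$ then $[a]\le s'$ for some $a$, and $s[a^{-1}]\le r$ implies $s\le rs'$.

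Fact 2.7 now gives a monotone homomorphism $\phi:S\to\mathbb R_{\ge0}$. Put $|a|=\phi([a])$ and $|0|=0$. This function is multiplicative, and it satisfies the triangle inequality by (3). Since $Z([1]+[3])=Z(4[1])$, we have $|3|=3$, so it is a nontrivial absolute value.

Suppose $1\in\operatorname{cl}W$, where $W$ has $d$ elements and $\theta=\max_{w\in W}|w|<1$. Let $W^j$ be the set of $j$-fold products from $W$. It has at most $(j+1)^d$ elements, and $1\in\operatorname{cl}(W^j)$ by (1). Put $s_j=\sum_{0\ne a\in W^j}[a]$. The set $\operatorname{cl}Z(s_j)$ is symmetric and contains $0$ and $1$, so $1\le s_j$ by (3). Therefore $1\le(j+1)^d\theta^j$ for all $j$, a contradiction. This proves (2). ∎

**Lemma 3.2.** *Fix the absolute value from Proposition 3.1. Let $\rho\ge1$ and $\varepsilon=1/(4\rho^3)$. If $|c'|\le\rho$ and $|c-c'|\ge1/\rho$, then some member of $\Omega$ has $D=\{z:|z|<\varepsilon\}$ inside one class and has $c,c'$ in different classes.*

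*Proof.* Let $E$ be as in Proposition 3.1. Put $\lambda=1/(c'-c)$ and $g_0(z)=\lambda(z-c)$, so that $g_0(c)=0$ and $g_0(c')=1$. If $g_0(D)$ lies in one $E$-class, pull $E$ back by $g_0$.

Otherwise there is $d\in D$ such that $g_0(d)$ is not equivalent to $-\lambda c'$. Put
$$g(z)=-\lambda z+\lambda^2d\,(c'-z).$$
Then $g(c)=g_0(d)$ and $g(c')=-\lambda c'$ are inequivalent, so $g$ is nonconstant. For $z\in D$ we have $|g(z)|\le\rho\varepsilon+\rho^2\varepsilon(\rho+\varepsilon)<1$. Pull $E$ back by $g$. ∎

## 4. Discontinuous characters shatter grids

Fix $n,m\geq 1$. A *grid* in a field $F$ is a family
$$b_\eta=a_{1,\eta_1}\cdots a_{n,\eta_n}\qquad(\eta\in[m]^n),$$
with all $a_{i,j}\in F$. For example, the powers $t^j$ with $0\le j<m^n$ form a grid, indexed by the base-$m$ digits of $j$.

Let $H\le F^\times$ and let $\chi:H\to A$ be a homomorphism to an additively written abelian group. A set $I\subseteq[m]^n$ is *cut out* on a grid if there are $x,x'\in F$ such that all $1+xb_\eta$ and $1+x'b_\eta$ lie in $H$ and
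$$I=\{\eta:\chi(1+xb_\eta)\ne\chi(1+x'b_\eta)\}.$$
Call $\chi$ *$d$-flexible* if there is a grid on which every set of size at most $d$ is cut out. Every $\chi$ is $0$-flexible. Say that $\chi$ *shatters* if it is $m^n$-flexible.

**Remark 4.1.** Suppose $F$ is a subfield of an $n$-dependent field $K$, possibly with extra structure, and $\ker\chi=H\cap Q$ with $Q$ definable in $K$. Then $\chi$ does not shatter once $m$ is large. This follows by considering the formula
$$(1+xy_1\cdots y_n)/(1+x'y_1\cdots y_n)\notin Q.$$

Call $\chi$ *repetitive* if one of the following holds.

* **(i)** $A$ is finite.
* **(ii)** $H=F^\times$, and $F$ contains a finite field $\mathbb F_q$ such that for no $y\in F\setminus\mathbb F_q$ is $c\mapsto\chi(y+c)$ injective on $\mathbb F_q$.

Below, $\Sigma$ denotes a finite nonempty set of nontrivial absolute values. The *$\Sigma$-topology* is the topology they generate.

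**Proposition 4.2.** *Let $F$ be infinite and finitely generated. Let $H\le F^\times$ be $\Sigma_0$-open and let $\chi:H\to A$ be repetitive. If $\ker\chi$ is not $\Sigma$-open for any $\Sigma\supseteq\Sigma_0$, then $\chi$ shatters.*

*Proof.* **Step 1: a family of partitions.** For $\Sigma\supseteq\Sigma_0$, let $\Omega_\Sigma$ consist of the equivalence relations $E$ on $F$ with the following property. For every finite $W\subseteq F$ there are $u\in F$, arbitrarily $\Sigma$-close to $0$, such that $1+uW\subseteq H$ and
$$c\mathrel Ec'\iff\chi(1+uc)=\chi(1+uc')\qquad(c,c'\in W).$$
This set is closed. It is affine-invariant because
$$1+u(a+\lambda c)=(1+ua)(1+u'c),\qquad u'=\frac{u\lambda}{1+ua},$$
and $u'\to0$ as $u\to0$.

Since $\ker\chi$ is not open, there is a sequence $u_k\to0$ with $1+u_k\in H\setminus\ker\chi$. Taking the limit along a nonprincipal ultrafilter gives $E\in\Omega_\Sigma$ in which $0$ and $1$ are inequivalent.

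**Step 2: $\Omega_\Sigma$ satisfies (R).** Let $V\subseteq F$ be finite with $|V|\ge2$. In case (ii), enlarge $V$ to a finite $\mathbb F_q$-subspace. For any $N$ we can choose $\lambda_1,\dots,\lambda_N\in F$ so that the map
$$V^N\to F,\qquad (z_i)\mapsto\sum_i\lambda_iz_i$$
is injective. Call its image $Y$.

In case (i), $E$ has at most $|A|$ classes, so some class has density at least $1/|A|$ in $Y$.

In case (ii), $Y$ is an $\mathbb F_q$-space. Every affine $\mathbb F_q$-line in it contains two distinct equivalent points. Indeed, for $u\ne0$ we have $1+u(a+\lambda c)=u\lambda(y+c)$ with $y=(1+ua)/(u\lambda)$, and the case $u=0$ is trivial. Two distinct points lie on exactly one line, so $Y$ contains at least $|Y|^2/q^2$ ordered equivalent pairs. Hence some class has density at least $q^{-2}$ in $Y$.

In both cases, Fact 2.5 gives a set $a+\lambda V$ inside one class, and $\lambda\neq0$ by injectivity. Pulling back $E$ proves (R).

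**Step 3: choice of scales.** Fix a finite set $C\subseteq F$. In case (i) take any $C$ with $|C|>|A|$, and in case (ii) take $C=\mathbb F_q$. Whenever $1+zC\subseteq H$, the map $\alpha\mapsto\chi(1+z\alpha)$ is not injective on $C$.

Let $M\geq1$. For $i=1,\dots,M$, let $w_i$ be the absolute value that Proposition 3.1 gives for $\Omega_{\Sigma_{i-1}}$, and put $\Sigma_i=\Sigma_{i-1}\cup\{w_i\}$. Repetitions among the $w_i$ are allowed.

Choose $\rho\geq1$ such that $|\alpha|_w<\rho$ and $|\alpha-\beta|_w>1/\rho$ for all distinct $\alpha,\beta\in C$ and all $w\in\Sigma_M$. Put $\varepsilon=1/(4\rho^3)$. By weak approximation, choose $t$ with $|t|_w>\rho/\varepsilon$ for all $w\in\Sigma_M$. For $j\in[M]$ and $\alpha\in C$ put
$$c_{j,\alpha}(x)=\frac{\alpha t^j}{1+x\alpha t^j}.$$
Then
$$1+(x+u)\alpha t^j=(1+x\alpha t^j)\,(1+u\,c_{j,\alpha}(x)).\tag{4}$$

Let $X_i$ be the set of $x\in F$ such that all $1+x\alpha t^j$ lie in $H$ and
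$$|t^{-j}c_{j,\alpha}(x)|_w<\rho,\qquad |t^{-j}(c_{j,\alpha}(x)-c_{j,\beta}(x))|_w>1/\rho,\qquad |t^{-j}c_{k,\alpha}(x)|_w<\varepsilon\ \ (k<j)$$
for all $w\in\Sigma_i$, $j\in[M]$ and distinct $\alpha,\beta\in C$. The set $X_i$ is $\Sigma_i$-open, and $0\in X_M\subseteq\dots\subseteq X_0$.

**Step 4: branching.** Call the function $\alpha\mapsto\chi(1+x\alpha t^j)$ on $C$ the *$j$-th row* of $x$. Let $j\in[M]$, $i=M-j$ and $x\in X_i$. Choose $\alpha\ne\beta$ at which the $j$-th row of $x$ takes equal values.

Apply Lemma 3.2 for $w_i$ and rescale by $t^j$. We get a member of $\Omega_{\Sigma_{i-1}}$ that separates $c_{j,\alpha}(x)$ from $c_{j,\beta}(x)$, and that has $0$ and all $c_{k,\gamma}(x)$ with $k<j$, $\gamma\in C$ in one class. Choose a witness $u$ for this finite configuration, so small that $x+u\in X_{i-1}$.

By (4), $x$ and $x+u$ have the same $k$-th row for every $k<j$. The $j$-th row of $x+u$ takes different values at $\alpha$ and $\beta$. Both $x$ and $x+u$ lie in $X_{i-1}$.

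Start with $x=0$ and branch in this way for $j=0,\dots,M-1$. Later stages do not alter earlier rows. So, writing
$$I_{\alpha\beta}(x)=\{j\in[M]:\chi(1+x\alpha t^j)\ne\chi(1+x\beta t^j)\},$$
we obtain $2^M$ different tuples $(I_{\alpha\beta}(x))_{\alpha,\beta\in C}$. For some pair $(\alpha,\beta)$ there are therefore at least $2^{M/|C|^2}$ different sets $I_{\alpha\beta}(x)$.

Take $M=s^n$ with $s$ large, and identify $[M]$ with $[s]^n$ by base-$s$ digits. By Fact 2.6 these sets shatter a product of $n$ sets of size $m$. The corresponding powers of $t$ form a grid on which every set is cut out, by pairs of the form $(x\alpha,x\beta)$. ∎

## 5. Arbitrary fields

Fix a prime $\ell$ and an abelian group $A$ with $\ell A=0$. Call a homomorphism $\chi:F^\times\to A$ *admissible* if $\operatorname{char}F\neq\ell$, $\sqrt{-1}\in F$, and $\chi$ is repetitive and does not shatter.

**Theorem 5.1.** *Let $F$ be any infinite field and let $\chi:F^\times\to A$ be admissible. Then there are nontrivial valuations $v_1,\dots,v_r$ on $F$, with $r<m^n$, such that $\chi$ vanishes on $\bigcap_i(1+\ell^2\mathfrak m_{v_i})$.*

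An empty intersection means $F^\times$. Valuations on finitely generated subfields can become trivial in the limit, so we prove a more precise statement.

There is $N_0=N_0(\ell,m,n)$ such that every nontrivial $A$-valued character of a finite field with more than $N_0$ elements shatters. Indeed, take a grid of distinct nonzero elements and put $x'=0$. By Weil's bound for multiplicative character sums, the tuple $(\chi(1+xb_\eta))_\eta$ takes every value in $(\operatorname{im}\chi)^{m^n}$ once the field is large enough.

Call a subgroup of $F^\times$ *basic* if it has one of these forms:

* **(I)** $\mathcal O_v^\times$, for a possibly trivial valuation $v$;
* **(II)** $1+\ell^2\mathfrak m_v$, where the residue field $Fv$ has characteristic $\ell$ or has at most $N_0$ elements.

**Lemma 5.2.** *If $|F|>N_0$ and $\chi$ is admissible, then there is $r\geq0$ such that $\chi$ is $r$-flexible and vanishes on an intersection of $r$ basic subgroups.*

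Necessarily $r<m^n$. The lemma implies Theorem 5.1: valuations of type (II) are nontrivial, and trivial valuations of type (I) can be discarded.

*Proof.* **Reduction to finitely generated fields.** Consider the finitely generated subfields $F'\subseteq F$ with more than $N_0$ elements that contain $\sqrt{-1}$, and in case (ii) also $\mathbb F_q$. The restrictions of $\chi$ to them are admissible. Suppose the lemma holds for each of them.

Take an ultrafilter on these subfields that contains $\{F':a\in F'\}$ for each $a\in F$. For almost all $F'$, the number $r$ and the types of the $r$ basic subgroups are the same. Let $\mathcal O_{F',i}$ be the valuation rings involved, and put
$$\mathcal O_i=\{a\in F:a\in\mathcal O_{F',i}\text{ for almost all }F'\}.$$
This is a valuation ring of $F$, whose maximal ideal and unit group are the corresponding limits. Both residue conditions in (II) pass to the limit. So $\chi$ vanishes on an intersection of $r$ basic subgroups of $F^\times$. It is $r$-flexible because one of its restrictions is.

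**Induction.** Let $\dim F$ be the transcendence degree of $F$ over the prime field, plus $1$ in characteristic $0$. We argue by induction on finite $\dim F$. The reduction then also covers infinite $\dim F$, and it lets us assume that $F$ is finitely generated.

If $F$ is finite, then $\chi$ is trivial by the choice of $N_0$, and $r=0$ works. So let $F$ be infinite.

By Proposition 4.2, $\ker\chi$ is $\Sigma$-open for some $\Sigma$, whose members we may take pairwise inequivalent. By weak approximation, $F^\times$ is dense in the product $\prod_{w\in\Sigma}F_w^\times$ of the multiplicative groups of the completions. So $\chi$ extends to a locally constant homomorphism on this product. Thus
$$\chi=\sum_{w\in\Sigma}\chi_w,$$
where each $\chi_w$ is the restriction to $F^\times$ of a locally constant homomorphism $F_w^\times\to A$.

Discard those $w$ with $\chi_w=0$. This removes all archimedean $w$, since for them $F_w=\mathbb C$. By Hensel's lemma, each remaining $\chi_w$ vanishes on $1+\ell^2\mathfrak m_w$. We make two observations.

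*(a) If each $\chi_w$ is $d_w$-flexible, then $\chi$ is $(\sum d_w)$-flexible.* By weak approximation, choose one grid whose parameters are $w$-close to those of the grid for $\chi_w$, for each $w$. Given $I$ with $|I|\le\sum d_w$, partition it into sets $I_w$ with $|I_w|\le d_w$. Choose $x,x'$ that are $w$-close to the witnesses for $I_w$, for each $w$. Then $\chi_w(1+xb_\eta)-\chi_w(1+x'b_\eta)$ is nonzero exactly for $\eta\in I_w$. The sum over $w$ is nonzero exactly on $I$.

In particular, no $\chi_w$ shatters.

*(b) Each remaining $\chi_w$ is $1$-flexible.* Take a grid of distinct nonzero elements, and $d$ with $\chi_w(d)\neq0$. Given $\eta$, put $x=(\pi-1)/b_\eta$ and $x'=(d\pi-1)/b_\eta$, with $\pi\ne0$ very small at $w$. At $\eta$ the two values of $\chi_w$ differ by $\chi_w(d)$. At $\nu\ne\eta$ both equal $\chi_w(1-b_\nu/b_\eta)$.

By (a), it suffices to prove the conclusion of the lemma for each $\chi_w$. Let $k$ be the residue field of $w$. If $\operatorname{char}k=\ell$ or $|k|\le N_0$, use (b) and the basic subgroup $1+\ell^2\mathfrak m_w$.

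Otherwise $\chi_w|_{\mathcal O_w^\times}$ induces a homomorphism $\bar\chi:k^\times\to A$. If $\bar\chi$ is $d$-flexible, then so is $\chi_w$, by lifting the parameters. Hence $\bar\chi$ does not shatter.

It is also repetitive. This is clear in case (i). In case (ii), suppose $c\mapsto\bar\chi(\bar y+c)$ were injective on $\mathbb F_q$. Choose a lift $y$ of $\bar y$ that is very large at all other $w'\in\Sigma$. Then each $\chi_{w'}(y+c)$ is independent of $c$, so $c\mapsto\chi(y+c)$ is injective, a contradiction.

Thus $\bar\chi$ is admissible. By Abhyankar's inequality $\dim k<\dim F$, so the induction hypothesis gives a number $\bar r$ for $\bar\chi$.

If $\bar r=0$, then $\chi_w$ vanishes on $\mathcal O_w^\times$, and we use (b). If $\bar r\ge1$, then $\chi_w$ is $\bar r$-flexible. It vanishes on the intersection of the preimages in $\mathcal O_w^\times$ of the $\bar r$ basic subgroups of $k^\times$. These preimages are basic subgroups for the composite valuations, because $\ell$ is a $w$-unit. ∎

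## 6. An $\ell$-henselian valuation

The next lemma adapts the Frobenius argument of [CFTY, §2 and §5.1] to $n$-dependence.

**Lemma 6.1.** *Let $K$ be an infinite $n$-dependent field of characteristic $p>0$, and let $\ell\neq p$ be prime. Then the quotient map $\chi:K^\times\to K^\times/K^{\times\ell}$ is repetitive.*

*Proof.* By Fact 2.1, $\overline{\mathbb F}_p\subseteq K$. Suppose (ii) fails for every $q$. Given $m$, choose $Q=p^f$ with $f\ge m^n$ and $Q\equiv1\pmod\ell$. Put $q=Q^p$, and choose $y\notin\mathbb F_q$ such that $c\mapsto\chi(y+c)$ is injective on $\mathbb F_q$. For $z\in\mathbb F_q$,
$$\chi(y^Q+z)=\chi\big((y+z^{1/Q})^Q\big)=\chi(y+z^{1/Q}).$$
Hence $\chi(y^Q+z)=\chi(y+z)$ if and only if $z\in\mathbb F_Q$.

Let $b\in\mathbb F_Q$. Every root of $z^p-z=b$ satisfies $z^Q=z+\operatorname{Tr}(b)$, where $\operatorname{Tr}$ is the trace from $\mathbb F_Q$ to $\mathbb F_p$. So all roots lie in $\mathbb F_q$, and they lie in $\mathbb F_Q$ exactly when $\operatorname{Tr}(b)=0$. Consider the formula
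$$\varphi(x,s,s';y_1,\dots,y_n):\quad\exists z\,\Big(z^p-z=xy_1\cdots y_n\ \wedge\ \frac{s'+z}{s+z}\in K^{\times\ell}\Big).$$
For $(s,s')=(y,y^Q)$ and $x,y_i\in\mathbb F_Q$, it says that $\operatorname{Tr}(xy_1\cdots y_n)=0$.

Write $\mathbb F_Q=\mathbb F_p(\theta)$. The grid $(\theta^j)_{j<m^n}$ is linearly independent over $\mathbb F_p$, so the traces $\operatorname{Tr}(x\theta^j)$ can be prescribed arbitrarily. Thus $\varphi$ shatters a product of $n$ sets of size $m$. As $m$ was arbitrary, this contradicts $n$-dependence. ∎

**Lemma 6.2.** *Let $K$ be an $n$-dependent field, possibly with extra structure, with $\ell\neq\operatorname{char}K$ and $\zeta=\zeta_\ell\in K$. Let $v_1,\dots,v_r$ be pairwise independent nontrivial valuations, generating a topology $\tau$. Assume that*

1. *some definable $\tau$-neighbourhood $B$ of $0$ is bounded for every $v_i$;*
2. *$K^{\times\ell}$ is $\tau$-open or has finite index in $K^\times$.*

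*Then $r\le1$.*

*Proof.* Suppose $r\ge2$. Rescale $B$ so that $B\subseteq(1-\zeta^a)\mathfrak m_{v_i}$ for all $i$ and all $0<a<\ell$. Let $K'$ be a $|K|^+$-saturated elementary extension of $K$ expanded by the $v_i$. Its reduct to the original language is $n$-dependent. Put
$$\mu_i=\{x\in K':v_i(x)>v_i(K^\times)\},\qquad G=\bigcap_i(1+\mu_i).$$
Each $\mu_i$ is the maximal ideal of a valuation ring of $K'$ containing $K$. So if $y^\ell\in G$, then $y\in\zeta^{a_i}(1+\mu_i)$ for suitable $a_i\in[\ell]$.

It follows that $G^\ell$ has index at most $\ell^r$ in $G\cap (K'^\times)^{\ell}$. By assumption 2, $G/G^\ell$ is finite. If in addition $y\in1+B(K')$, then all $a_i$ are $0$. Since $G\subseteq1+B(K')$, we get
$$G^\ell=G\cap Q,\qquad Q=\{y^\ell:y\in1+B(K')\},$$
and $Q$ is definable in the original language.

By approximation and saturation, there is $e\in\mu_1$ with $e-1\in\mu_i$ for all $i\ge2$. It is a nonzero element of $\mu_1$, so it is transcendental over $K$. Let $F_0$ be the prime field with $\zeta$ adjoined, and put $F=F_0(e)$. Let $w_0,w_1$ be absolute values of $F$ for the places $e=0$ and $e=1$. The group
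$$H=\{f(e):f\in F_0(T),\ f(0)=f(1)=1\}$$
is $\{w_0,w_1\}$-open and is contained in $G$. Let $\chi:H\to G/G^\ell$ be the natural map.

Given $\Sigma\supseteq\{w_0,w_1\}$, choose $y\in F$ close to $\zeta$ at $w_0$, and close to $1$ at the members of $\Sigma$ inequivalent to $w_0$. Then $y^\ell$ lies in $H$ and is as $\Sigma$-close to $1$ as we wish. Its $\ell$-th roots are the elements
$$\zeta^ay\in\zeta^{a+1}(1+\mu_1)\cap\zeta^a(1+\mu_2),$$
and none of them lies in $G$. So $\ker\chi$ is not $\Sigma$-open.

By Proposition 4.2, $\chi$ shatters for every $m$. This contradicts Remark 4.1. ∎

**Theorem 6.3.** *Let $K$ be an infinite $n$-dependent field and let $\ell\neq\operatorname{char}K$ be prime. Suppose $\zeta_\ell,\sqrt{-1}\in K$ and $P=K^{\times\ell}\ne K^\times$. If $\operatorname{char}K=0$, suppose also that $P$ has finite index. Then $K$ has a nontrivial $\ell$-henselian valuation.*

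*Proof.* By Lemma 6.1 and Remark 4.1, the map $K^\times\to K^\times/P$ is admissible for large $m$. Theorem 5.1 gives nontrivial valuations $v_1,\dots,v_r$ with
$$\bigcap_iU_i\subseteq P,\qquad U_i=1+\ell^2\mathfrak m_{v_i}.$$
Take $r$ minimal. Then $r\ge1$. The $v_i$ are pairwise independent, since two dependent ones could be replaced by a common nontrivial coarsening.

Each $PU_i$ is a proper subgroup of $K^\times$. Suppose for instance that $PU_r=K^\times$, and let $x\in\bigcap_{i<r}U_i$. Write $x\in y^\ell U_r$. By approximation, choose $y'\in yU_r\cap\bigcap_{i<r}U_i$. Then $x/y'^\ell\in\bigcap_iU_i$, so $x\in P$. This contradicts minimality.

By approximation, choose $c\in K^\times$ outside every $PU_i$. The definable set
$$B=\{u:1+u\in P,\ 1+cu\in P\}$$
is a neighbourhood of $0$ in the topology generated by the $v_i$. It is bounded for each $v_i$: if $v_i(u)$ is sufficiently negative, then $(1+cu)/(1+u)\in cU_i$, which is disjoint from $P$. Lemma 6.2 gives $r=1$. So $1+\ell^2\mathfrak m_v\subseteq P$ for a nontrivial valuation $v$.

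Suppose some nontrivial coarsening $v'$ of $v$, possibly $v$ itself, has residue characteristic different from $\ell$. Then $1+\mathfrak m_{v'}\subseteq P$, so $v'$ is $\ell$-henselian [EP, §4.2].

Otherwise $\mathcal O_v[1/\ell]=K$, and $v$ has a rank one coarsening $v'$. Since $P$ is $v'$-open, every element of $K^\times$ that is an $\ell$-th power in the completion lies in $P$. By Kummer theory, $v'$ extends uniquely to every cyclic extension of degree $\ell$. Hence it is $\ell$-henselian [EP, §4.2]. ∎

## 7. Proofs of the main results

### Proof of Theorem B(1)

Suppose $v$ is not henselian. Then it has two distinct, hence incomparable, extensions to some finite Galois extension $L$. Their rings $\mathcal O_1,\mathcal O_2$ are definable when $L$ is interpreted in $(K,v)$. Indeed, the integral closure of $\mathcal O_v$ in $L$ is definable and semilocal, so its maximal ideals and its localizations at them are definable.

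The join $\mathcal O=\{xy:x\in\mathcal O_1,\ y\in\mathcal O_2\}$ is also definable. Its residue field $k$ carries two independent nontrivial valuations, and $k$ with both of them is $n$-dependent. The intersection of their valuation rings satisfies assumption 1 of Lemma 6.2.

If $\operatorname{char}k=0$, then $k^\times/k^{\times2}$ is finite, being a quotient of $\mathcal O^\times/\mathcal O^{\times2}\le L^\times/L^{\times2}$. This contradicts Lemma 6.2 with $\ell=2$.

If $\operatorname{char}k>0$, both valuations are henselian by Fact 2.2. So $k$ is separably closed by F. K. Schmidt's theorem [EP, §4.4]. This contradicts Lemma 6.2 for any prime $\ell\ne\operatorname{char}k$. ∎

### The canonical henselian valuation

**Proposition 7.1.** *Let $K$ be an infinite $n$-dependent field that has positive characteristic or satisfies* (F).

1. *$K$ is separably closed, is real closed, or has a nontrivial definable henselian valuation.*
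2. *$Kv_K$ is finite, separably closed or real closed.*

*Proof.* By Fact 2.2 and Theorem B(1), every definable valuation on $K$ is henselian.

Suppose a field $k$ is neither separably closed nor real closed. By the Artin–Schreier theorem, the absolute Galois group of $k(\sqrt{-1})$ is nontrivial and torsion-free, so it has an infinite Sylow subgroup. Hence there is a prime $\ell$ such that:

$(*)$ every finite extension of $k$ has a finite separable extension that admits a cyclic extension of degree $\ell$.

(1) Suppose $K$ is neither separably closed nor real closed, and take $\ell$ as in $(*)$ for $k=K$. By Fact 2.1, $\ell\ne\operatorname{char}K$. Choose a finite extension $L$ of $K(\zeta_\ell,\sqrt{-1})$ that has a cyclic extension of degree $\ell$. It is interpretable in $K$, hence $n$-dependent. By Theorem 6.3 and Fact 2.3, $v_L^\ell$ is nontrivial and definable. Its restriction to $K$ is nontrivial and definable, and therefore henselian.

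(2) Suppose $k=Kv_K$ is infinite and neither separably closed nor real closed. Take $\ell$ as in $(*)$. Finite separable extensions of $k$ lift to $K$, so $\ell\neq\operatorname{char}K$ by Fact 2.1. Choose a finite unramified extension $L$ of $K(\zeta_\ell,\sqrt{-1})$ whose residue field $k'$ has a cyclic extension of degree $\ell$. Let $v'$ be the extension of $v_K$ to $L$, and put $w=v_L^\ell$.

The restriction $w|_K$ is definable, hence henselian, hence a coarsening of $v_K$ by Fact 2.3(1). By uniqueness of extensions, $w$ is a coarsening of $v'$. So $\bar L=Lw$ has a henselian valuation with residue field $k'$. In particular, $\bar L$ is infinite and has a cyclic extension of degree $\ell$.

The field $\bar L$ is interpretable in $K$, so it is $n$-dependent. By Fact 2.1, $\operatorname{char}\bar L\ne\ell$. Thus $\zeta_\ell,\sqrt{-1}\in\bar L$ and $\bar L^{\times\ell}\ne\bar L^\times$. If $\operatorname{char}\bar L=0$, then $\bar L^\times/\bar L^{\times\ell}$ is finite by (F), being a subquotient of $L^\times/L^{\times\ell}$.

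Theorem 6.3 gives a nontrivial $\ell$-henselian valuation on $\bar L$. Composing it with $w$ gives an $\ell$-henselian valuation on $L$ strictly finer than $w$. This contradicts Fact 2.3(2). ∎

### Proof of Theorem A

The implication (2)⇒(1) is trivial.

Assume (1). By Fact 2.1, $K$ has no finite separable extension of degree divisible by $p$, and $Kv_K$ contains $\overline{\mathbb F}_p$. So $Kv_K$ is separably closed by Proposition 7.1(2). This proves (3).

Assume (3), with valuation $v$. If $v$ is trivial, then $K$ is separably closed, hence stable. Suppose $v$ is nontrivial. For $a,b\in K^\times$, the roots of the separable polynomial $X^p-bX-a$ form an affine line over $\mathbb F_p$. The Galois group acts affinely on this line and has order prime to $p$, so it fixes a root $x\in K$. If $v(b)$ is large, then $v(x^p-a)>v(a)$.

Hence the value group is $p$-divisible, and the residue field is perfect and so algebraically closed. Finite separable extensions have degree prime to $p$, so they are defectless. Fact 2.4(1) gives (2).

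Under (3), the absolute Galois group equals the inertia group of $v$, and the ramification group is trivial because it is pro-$p$. So the absolute Galois group is abelian. The last assertion is Proposition 7.1(1). ∎

### Proof of Theorem B(2)

Finite, separably closed and real closed fields are NIP. So $K$ is NIP by Proposition 7.1(2) and Fact 2.4(2). The rest is Proposition 7.1(1). ∎

### Proof of Corollary C

A nontrivial definable valuation gives the strict order property, so (1) follows from Theorem A.

An infinite superrosy field is perfect, satisfies (F), and has no nontrivial definable valuation; see [EKP] and [Kr]. By Proposition 7.1(1), if it is $n$-dependent then it is algebraically closed or real closed. Supersimple fields are superrosy and are not real closed. ∎
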